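\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mdframed,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\APP}{\operatorname{APP}}
\newcommand{\MPP}{\operatorname{MPP}}
\newcommand{\WNZF}{\operatorname{WNZF}}

\title{Minimum Cost Postman Tours: Breaking the $3/2$ Barrier\\ via Modular Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Chinese postman problem is solved by matchings in undirected graphs and by flows in directed graphs. It becomes NP-hard when edges and arcs are mixed, and more generally when the cost of an edge depends on the direction of travel. The best known approximation factor for both the mixed and the asymmetric (or windy) postman problem has been $3/2$ since the work of Raghavachari and Veerasamy in 1999. We give a deterministic $(10/7+\eps)$-approximation for both problems, for every fixed $\eps>0$, and show that the classical LP relaxation with odd-cut inequalities has integrality gap at most $10/7$.

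Our starting point is the connection, drawn by Chandrasekaran, Liu, and Ravi, between postman tours and minimum cost nowhere-zero flows. We round the LP using a real-valued flow modulo $2$ whose values are close to odd integers. The same method gives a $(\frac{\lambda+2}{\lambda-2}+\eps)$-approximation for minimum cost nowhere-zero flow when every odd cut has at least $\lambda\ge3$ edges.
\end{abstract}

\section{Introduction}

A closed walk that traverses every edge of a graph faces two obstructions. One is parity: it must cross every cut an even number of times. The other is balance: it must cross every cut equally often in the two directions. Edmonds and Johnson \cite{EJ} showed how to pay optimally for either obstruction on its own. In a road network with both one-way and two-way streets, the two interact. Nowhere-zero flows face the same two obstructions, and we use ideas from their theory to improve the approximation factor for postman problems.

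We start with the definitions. Let $G=(V,E)$ be a connected undirected graph, possibly with parallel edges but without loops. Each edge $e$ gives two opposite arcs $e^+\in E^+$ and $e^-\in E^-$. For $U\subseteq V$, let $\delta(U)$ be the set of edges between $U$ and $V\setminus U$, and let $\delta^+(U)$ and $\delta^-(U)$ be the arcs of $E^+\cup E^-$ that leave and enter $U$. The cut $\delta(U)$ is \emph{odd} if $|\delta(U)|$ is odd. A \emph{postman tour} is a vector $X:E^+\cup E^-\to\Z_{\ge0}$ with
\[
X(\delta^+(v))=X(\delta^-(v))\quad\forall v\in V,\qquad X(e^+)+X(e^-)\ge1\quad\forall e\in E.
\]
By Euler's theorem, these are exactly the traversal counts of closed walks that use every edge. We study two problems.

\begin{mdframed}
\textbf{Asymmetric postman problem ($\APP$)}:\\
\begin{tabular}{ll}
\textbf{Given:}& A connected graph $G=(V,E)$ and costs $c:E^+\cup E^-\to\Z_{\ge0}$.\\
\textbf{Goal:}& Find a postman tour $X$ minimizing $c^\top X$.
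\end{tabular}
\end{mdframed}

\begin{mdframed}
\textbf{Mixed postman problem ($\MPP$)}:\\
\begin{tabular}{ll}
\textbf{Given:}& A connected graph $G=(V,E)$, one-way edges $A\subseteq E$, and costs $c(e^+)=c(e^-)\in\Z_{\ge0}$.\\
\textbf{Goal:}& Find a postman tour $X$ with $X(e^-)=0$ for all $e\in A$, minimizing $c^\top X$.
\end{tabular}
\end{mdframed}

A \emph{nowhere-zero $k$-flow} is a postman tour that uses each edge in only one direction and at most $k-1$ times. Following \cite{CLR}, we write $\WNZF(k)$ for the problem of finding a cheapest one, where $k=\infty$ is allowed. All instances are assumed to be feasible.

\subsection{Background, Motivations, and Connections}

\noindent\textbf{Postman problems.}
Edmonds and Johnson \cite{EJ} solved $\MPP$ when $A=\emptyset$, when $A=E$, and when all degrees are even. Papadimitriou \cite{Pap} proved that it is NP-hard in general. Frederickson \cite{Fre} showed that a heuristic from \cite{EJ} is a $2$-approximation, and obtained the factor $5/3$ by combining it with a second heuristic. Raghavachari and Veerasamy \cite{RV1} improved this to $3/2$.

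The more general problem $\APP$ was introduced by Minieka \cite{Min} and is also called the windy postman problem. Win \cite{Win} solved it in Eulerian graphs and gave a $2$-approximation in general. Raghavachari and Veerasamy \cite{RV2} reached $3/2$ here as well. To our knowledge, neither bound has been improved since.

\vspace{1mm}
\noindent\textbf{Minimum cost nowhere-zero flows.}
Chandrasekaran, Liu, and Ravi \cite{CLR} viewed $\WNZF(\infty)$ as $\APP$ with orientation constraints. For $k\ge6$, they find a nowhere-zero $6k$-flow of cost at most $6$ times the optimum of $\WNZF(k)$. Their algorithm scales the net flow of an LP solution and adds a nowhere-zero $6$-flow \cite{Sey} with the better of its two signs. We follow the same outline. However, the flow that we add is tailored to the LP solution, and this lets us scale by much less.

\vspace{1mm}
\noindent\textbf{Flows with prescribed residues.}
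Tutte \cite{Tut} showed that flows conserved modulo an integer can be turned into ordinary flows. Thomassen \cite{Tho} and Lov\'asz, Thomassen, Wu, and Zhang \cite{LTWZ} proved that highly edge-connected graphs have orientations with prescribed imbalances modulo an integer. Jafari \cite{Jaf1,Jaf2} recently obtained prescribed-residue theorems with quantitative bounds governed by tree packing. Lemma~\ref{lem:trees} below is a statement of this kind, and we claim no novelty for its existence part. We prove it in full because we need a polynomial-time version.

\subsection{Our Results}

Our main result goes below $3/2$ for both postman problems.

\begin{theorem}\label{thm:main}
For every fixed $\eps>0$, $\APP$ and $\MPP$ admit a deterministic polynomial-time $(10/7+\eps)$-approximation.
\end{theorem}

The guarantee is relative to the following relaxation, which is a standard basis for cutting-plane algorithms (see \cite{GW}):
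\begin{equation}\label{eq:LP}
\begin{aligned}
\min\ & c^\top x\\
\text{s.t. }& x(\delta^+(v))=x(\delta^-(v)) &&\forall v\in V,\\
& x(e^+)+x(e^-)\ge1 &&\forall e\in E,\\
& \sum_{e\in\delta(U)}\big(x(e^+)+x(e^-)-1\big)\ge1 &&\text{for every odd cut }\delta(U),\\
& x\ge0.
\end{aligned}\tag{$\mathcal P$}
\end{equation}
Theorem~\ref{thm:main} follows from a rounding theorem that does not involve the costs. Throughout, to \emph{compute} a random object means to list its possible values and their probabilities.

\begin{theorem}\label{thm:round}
Fix $\eps>0$. Given a rational feasible solution $x$ of \eqref{eq:LP}, one can compute in polynomial time a random postman tour $X$ such that
\[
\E[X(a)]\le\tfrac{10}{7}(1+\eps)\,x(a)\qquad\forall a\in E^+\cup E^-.
\]
Consequently, the integrality gap of \eqref{eq:LP} is at most $10/7$.
\end{theorem}

When there are no small odd cuts, the method is nearly optimal, even if each edge may be used in only one direction.

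\begin{theorem}\label{thm:nzf}
Fix $\eps>0$. Suppose that every odd cut of $G$ has at least $\lambda\ge3$ edges, and let $\rho=\frac{\lambda+2}{\lambda-2}+\eps$. For every $k$, finite or infinite, one can find in polynomial time a nowhere-zero $(\lceil\rho k\rceil+2)$-flow of cost at most $\rho$ times the optimum of $\WNZF(k)$. On these graphs, $\APP$ and $\MPP$ also admit a $\rho$-approximation.
\end{theorem}

Every $2$-edge-connected graph satisfies the hypothesis with $\lambda=3$. Table~\ref{tab:main} summarizes the approximation factors.

\begin{table}[htbp]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|}
\hline
\textbf{Problem}&\textbf{Earlier factor}&\textbf{General graphs}&\textbf{Odd cuts of size $\ge\lambda$}\\ \hline
$\MPP$&$3/2$ \cite{RV1}&$10/7+\eps$ (Theorem~\ref{thm:main})&$\frac{\lambda+2}{\lambda-2}+\eps$ (Theorem~\ref{thm:nzf})\\ \hline
$\APP$&$3/2$ \cite{RV2}&$10/7+\eps$ (Theorem~\ref{thm:main})&$\frac{\lambda+2}{\lambda-2}+\eps$ (Theorem~\ref{thm:nzf})\\ \hline
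$\WNZF(\infty)$&$6$ \cite{CLR}&$5+\eps$ (Theorem~\ref{thm:nzf})&$\frac{\lambda+2}{\lambda-2}+\eps$ (Theorem~\ref{thm:nzf})\\ \hline
\end{tabular}
\caption{Approximation factors for postman tours and nowhere-zero flows.}\label{tab:main}
\end{table}

\subsection{Techniques}

Let $f(e)=x(e^+)-x(e^-)$ be the net flow of an LP solution. Two kinds of edges are in conflict. An edge with $x(e^+)=x(e^-)=1/2$ has net flow zero. Unless we perturb $f$ there by about one unit, the tour traverses it twice. An edge with $x(e^+)=1$ and $x(e^-)=0$ may be one-way. A unit perturbation in the wrong direction is then affordable only if $f$ is first doubled. So we need a perturbation that is large on edges of the first kind and small on edges of the second kind.

We construct it modulo $2$. Each edge receives a \emph{tolerance} $t(e)$ determined by $x$. We look for real numbers, within $t(e)$ of $1$, that satisfy flow conservation modulo $2$. Such numbers can be found, up to a small error, whenever every odd cut has total tolerance at least $2$. Contraction and splitting-off reduce this statement to graphs with many disjoint spanning trees. In those graphs, the numbers come from an electrical flow of locally minimum energy.

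The odd-cut inequalities guarantee only one unit of slack on an odd cut. The missing tolerance comes from balance: if one edge carries net flow across a cut, then other edges carry it back, and net flow also earns tolerance. Finally, we lift the modular flow to a random circulation $p$ with mean $\frac43f$, and round $\frac47p+\frac23f$ to a tour. The analysis reduces to one inequality for each edge.

\vspace{1mm}
\noindent\textbf{Organization.}
Section~\ref{sec:prelim} collects basic facts on rounding circulations. Section~\ref{sec:parity} constructs small flows with prescribed parities. Section~\ref{sec:postman} proves Theorems~\ref{thm:main} and~\ref{thm:round}, and Section~\ref{sec:nzf} proves Theorem~\ref{thm:nzf}.

\section{Preliminaries}\label{sec:prelim}

We may assume that $\eps$ is rational and at most $1$. We write $s_+=\max\{s,0\}$. For real numbers or vectors, $a\equiv b$ means that every entry of $a-b$ is an even integer. The indicator vector of a set $T$ is $\one_T$, and $\one_v=\one_{\{v\}}$.

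We use $E^+$ as a reference orientation. If $e^+=(u,v)$, let $\chi_e=\one_u-\one_v$. The \emph{boundary} of $f\in\R^E$ is $\partial f=\sum_e f(e)\chi_e$, and $f$ is a \emph{circulation} if $\partial f=0$. A negative value means flow along $e^-$. For an even-sized set $T\subseteq V$, a \emph{$T$-cut} is a cut $\delta(U)$ with $|U\cap T|$ odd. If $T$ is the set of odd-degree vertices, then the $T$-cuts are exactly the odd cuts, and $\partial\one_E\equiv\one_T$.

The following standard fact combines total unimodularity of incidence matrices with the algorithmic Carath\'eodory theorem (see \cite{Sch}).

\begin{prop}\label{prop:TU}
Let $a\in\Q^E$ have integral boundary. One can compute in polynomial time a random vector $q\in\Z^E$ with $\partial q=\partial a$, $\E[q]=a$, and $q(e)\in\{\lfloor a(e)\rfloor,\lceil a(e)\rceil\}$ for every $e\in E$.
\end{prop}

We use it in two ways. The first turns a circulation into a tour. Define
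\[
h(s)=\begin{cases}(1-s)_+,&s\ge0,\\ \max\{1,-s\},&s\le0.\end{cases}
\]
For an integer $s$, this is the least number of backward traversals of an edge that must be visited and has net flow $s$.

\begin{lemma}\label{lem:tour}
Given a rational circulation $\phi$, one can compute in polynomial time a random postman tour $X$ with
\[
\E[X(e^-)]=h(\phi(e)),\qquad \E[X(e^+)]=h(\phi(e))+\phi(e)\qquad\forall e\in E.
\]
If $|\phi(e)|\ge1$ for all $e$, then $X$ is always a nowhere-zero flow and uses each edge $e$ at most $\lceil|\phi(e)|\rceil$ times.
\end{lemma}
\begin{proof}
Apply Proposition~\ref{prop:TU} to $\phi$. Set $X(e^-)=h(q(e))$ and $X(e^+)=h(q(e))+q(e)$. An edge with $q(e)=0$ is traversed once in each direction, and any other edge is traversed $|q(e)|$ times in one direction. As $q$ is a circulation, $X$ is a postman tour. The function $h$ is affine between consecutive integers, so $\E[h(q(e))]=h(\phi(e))$. Finally, $|\phi(e)|\ge1$ implies $1\le|q(e)|\le\lceil|\phi(e)|\rceil$.
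\end{proof}

The second use is Tutte's lifting of modular flows \cite{Tut}, with a prescribed mean.

\begin{lemma}\label{lem:lift}
Let $\psi\in\Q^E$ satisfy $\partial\psi\equiv0$, and let $m$ be a rational circulation. One can compute in polynomial time a random circulation $p\equiv\psi$ with $\E[p]=m$ and
\[
\Pr[p(e)=a]=\Big(1-\frac{|a-m(e)|}{2}\Big)_+\qquad\forall e\in E,\ a\in\psi(e)+2\Z.
\]
\end{lemma}
\begin{proof}
The vector $(m-\psi)/2$ has integral boundary. Round it to $q$ by Proposition~\ref{prop:TU}, and let $p=\psi+2q$. Then $\partial p=0$ and $\E[p]=m$. The value $p(e)$ is the nearest point of $\psi(e)+2\Z$ either below or above $m(e)$, so its mean determines its distribution.
\end{proof}

\section{Small flows with prescribed parities}\label{sec:parity}

In this section we prove the following theorem.

\begin{theorem}\label{thm:parity}
Fix $\eps>0$. Let $T\subseteq V$ have even size, and let $t\in\Q_{\ge0}^E$ satisfy $t(\delta(U))\ge2$ for every $T$-cut $\delta(U)$. One can find in polynomial time $\xi\in\Q^E$ such that
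\[
\partial\xi\equiv\one_T\qquad\text{and}\qquad|\xi(e)|\le\min\{1,t(e)+\eps\}\quad\forall e\in E.
\]
\end{theorem}

We need some facts about electrical networks (see \cite{LP}). Consider a connected graph with positive conductances $w$ and Laplacian $L=\sum_e w(e)\chi_e\chi_e^\top$. On the vectors in $\R^V$ with coordinate sum zero, define the inner product $\langle a,b\rangle=a^\top L^\dagger b$, where $L^\dagger$ is the pseudoinverse. Norms and distances of vectors in this section refer to this inner product.

The number $\|\one_u-\one_v\|^2$ is the effective resistance between $u$ and $v$. It does not decrease when conductances decrease. For $u\ne v$ it is at least $1/w(\delta(u))$, and it is at most $\sum_{e\in P}1/w(e)$ for any $u$--$v$ path $P$. Put $\mu(e)=w(e)\|\chi_e\|^2$.

Every vector $a$ with sum zero satisfies $\sum_e w(e)\langle\chi_e,a\rangle^2=\|a\|^2$. Let $W$ be a subspace of such vectors and $\Pi$ the orthogonal projection onto it. Summing over an orthonormal basis of $W$ gives $\sum_e w(e)\|\Pi\chi_e\|^2=\dim W$. By Pythagoras, every $S\subseteq E$ therefore satisfies
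\begin{equation}\label{eq:dim}
\sum_{e\in S}\mu(e)\le\dim W+\sum_{e\in S}w(e)\operatorname{dist}(\chi_e,W)^2.
\end{equation}

\subsection{Balanced conductances of polynomial size}

We first choose conductances that make every $\mu(e)$ small. The procedure follows the fitting of spanning tree marginals by Asadpour et al.\ \cite{AGMOS}. We need the additional fact that the ratio between any two conductances stays polynomially bounded.

\begin{lemma}\label{lem:cond}
Fix an integer $K\ge1$ and a rational $\beta>1$. There is a constant $C$ with the following property. Given a graph with $M\ge1$ edges that contains $K$ edge-disjoint spanning trees, one can find in polynomial time conductances $w(e)\in[M^{-C},1]$ with $\mu(e)\le\beta^2/K$ for all $e$.
\end{lemma}
\begin{proof}
Maintain integer levels $\ell(e)$, initially zero, and let $w(e)=\beta^{-\ell(e)}$. While some edge has $\mu(e)>\beta^2/K$, increase its level by one. Effective resistances do not decrease. So this step leaves $\mu(e)>\beta/K$ and does not decrease $\mu$ on any other edge. Hence, at all times,
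\begin{equation}\label{eq:inv}
\ell(e)\ge1\quad\Longrightarrow\quad\mu(e)\ge\beta/K.
\end{equation}

Write $\beta=1+\zeta$. Choose an integer $J\ge1$ and then a real $\alpha>1$, both depending only on $K$ and $\beta$, such that
\[
\sum_{i>J}\beta^{-i/2}\le\frac{\zeta^2}{128K^2},\qquad \alpha\le\sqrt\beta,\qquad \alpha^J\le1+\frac\zeta4.
\]
We claim that no level ever exceeds $\log_\alpha M$. This bounds the number of steps by $M\log_\alpha M$ and proves the lemma with $C=\log_\alpha\beta$.

Suppose that the claim fails at some moment. For $j\in\Z$, let $S_j=\{e:\ell(e)\ge j\}$. Choose $j$ maximizing $\alpha^j|S_j|$, and put $s=|S_j|$. The maximum exceeds $M$, so $j\ge1$ and $s>0$. Moreover, $|S_{j-i}|\le\alpha^is$ for all $i\ge0$.

Let $F$ be a maximal spanning forest of the graph with $S_{j-J}$ deleted, and let $\kappa$ be its number of components. Each of the $K$ disjoint spanning trees has at least $\kappa-1$ edges in $S_{j-J}$. Thus
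\[
\kappa-1\le\frac{|S_{j-J}|}{K}\le\Big(1+\frac\zeta4\Big)\frac sK.
\]
Give each edge $e$ of $F$ length $1/w(e)$. All these edges have level less than $j-J$, so their total length is
\[
\Lambda\le\sum_{i>J}|S_{j-i}|\,\beta^{j-i}\le s\beta^j\,\frac{\zeta^2}{128K^2}.
\]

Let $\Delta=\zeta\beta^j/(16K)$. Take an inclusion-wise maximal set $Q$ of vertices whose pairwise distances in $F$ exceed $\Delta$, where different components are at infinite distance. View edges as line segments. In a component with at least two vertices of $Q$, the balls of radius $\Delta/2$ around these vertices are disjoint, and each contains length at least $\Delta/2$. Therefore
\[
|Q|\le\kappa+\frac{2\Lambda}{\Delta}\le\kappa+\frac{\zeta s}{4K}.
\]

Let $W$ be the space of vectors with sum zero that are supported on $Q$, so $\dim W=|Q|-1$. By maximality of $Q$, every vertex $v$ has some $v'\in Q$ with $\|\one_v-\one_{v'}\|^2\le\Delta$. Hence $\operatorname{dist}(\chi_e,W)^2\le4\Delta$ for every edge $e$. Since $w(e)\le\beta^{-j}$ on $S_j$, inequalities \eqref{eq:inv} and \eqref{eq:dim} give
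\[
(1+\zeta)\frac sK\le\sum_{e\in S_j}\mu(e)\le|Q|-1+4\Delta\beta^{-j}s\le\Big(1+\frac{3\zeta}{4}\Big)\frac sK,
\]
a contradiction.
\end{proof}

\subsection{Graphs with many disjoint spanning trees}

A graph with many disjoint spanning trees can realize any real boundary modulo $2$ by a small flow.

\begin{lemma}\label{lem:trees}
Fix an integer $K\ge1$ and $\eta>0$. Let $H=(V,E)$ contain $K$ edge-disjoint spanning trees, and let $b\in\Q^V$ satisfy $b(V)\equiv0$. One can find in polynomial time $\xi\in\Q^E$ with $\partial\xi\equiv b$ and $|\xi(e)|\le(1+\eta)/K$ for all $e$.
\end{lemma}
\begin{proof}
Let $n=|V|$ and $M=|E|$. We may assume $n\ge2$. Choose a rational $\beta>1$ with $\beta^3\le1+\eta$, and take the conductances of Lemma~\ref{lem:cond}.

Start with a vector $b'\equiv b$ that has sum zero and whose entries, except at one vertex $v_0$, lie in $[0,2)$. It exists because $b(V)\equiv0$. Since $b'=\sum_{v\ne v_0}b'(v)(\one_v-\one_{v_0})$, we have $\|b'\|^2\le4n^3M^C$.

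While some edge $e$ and sign $\sigma\in\{\pm1\}$ satisfy $\sigma\langle b',\chi_e\rangle>\beta\|\chi_e\|^2$, replace $b'$ by $b'-2\sigma\chi_e$. This preserves both the congruence and the coordinate sum. It decreases $\|b'\|^2$ by
\[
4\sigma\langle b',\chi_e\rangle-4\|\chi_e\|^2>4(\beta-1)\|\chi_e\|^2\ge4(\beta-1)/M.
\]
So the process stops after polynomially many steps.

Return $\xi(e)=w(e)\langle b',\chi_e\rangle$. Then $\partial\xi=LL^\dagger b'=b'\equiv b$. The stopping condition gives $|\xi(e)|\le\beta\mu(e)\le\beta^3/K$.
\end{proof}

\subsection{Graphs with large $T$-cuts}

We pass to general graphs by contraction and splitting-off, as in the packing of Steiner forests in Eulerian graphs by Chekuri and Shepherd \cite{CS}. Here \emph{Eulerian} means that all degrees are even; connectivity is not required. To \emph{split off} a vertex $s$ means to pair up its edges, replace each pair $us,sv$ by an edge $uv$, and delete $s$ and any loops.

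\begin{theorem}[Lov\'asz \cite{Lov}]\label{thm:split}
Any vertex $s$ of an Eulerian graph can be split off so that the edge-connectivity between every two other vertices is unchanged.
\end{theorem}

Such a pairing can be found one pair at a time by maximum flow computations.

\begin{lemma}\label{lem:euler}
Fix an integer $K\ge1$ and $\eta>0$. Let $H=(V,E)$ be Eulerian, let $T\subseteq V$ have even size, and suppose that every $T$-cut has at least $2K$ edges. One can find in polynomial time $\xi\in\Q^E$ with $\partial\xi\equiv\one_T$ and $|\xi(e)|\le(1+\eta)/K$ for all $e$.
\end{lemma}
\begin{proof}
We first restate the hypothesis. Call two vertices equivalent if no cut with fewer than $2K$ edges separates them. We claim that all $T$-cuts have at least $2K$ edges if and only if every equivalence class contains an even number of vertices of $T$.

If every class is even in this sense, then a shore of a smaller cut is a union of classes, so the cut is not a $T$-cut. Conversely, the classes are the components of a Gomory--Hu tree after its edges of weight less than $2K$ are deleted. The complement of a class is thus a disjoint union of shores of cuts with fewer than $2K$ edges. If none of these is a $T$-cut, then the class is even.

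We now use induction on $|V|$, the case $|V|=1$ being trivial.

Suppose first that some vertex $s$ has degree less than $2K$. Then $s\notin T$ and $\{s\}$ is a class. Split off $s$ using Theorem~\ref{thm:split}. The new graph is Eulerian and the other classes are unchanged, so induction applies. Route the value of each new edge $uv$ along the two edges that it replaced, and put zero on pairs that became loops. This gives the required $\xi$.

Otherwise $|E|\ge K|V|$, so $E$ is dependent in the union of $K$ copies of the graphic matroid. By Nash-Williams' forest covering theorem, a circuit of this matroid has $K(|U|-1)+1$ edges, where $U$ is its vertex set and $|U|\ge2$. Deleting one of its edges leaves $K$ edge-disjoint spanning trees of $H[U]$. Such a circuit can be found by matroid partitioning (see \cite{Sch}).

Contract $U$ and delete the loops. Put the new vertex in $T$ exactly when $|T\cap U|$ is odd. The hypotheses are preserved, so induction gives values $\xi$ on the edges outside $H[U]$. Extend $\xi$ by zero. The vector $b=\one_T-\partial\xi$ satisfies $b(v)\equiv0$ for $v\notin U$, and $b(U)\equiv0$. Applying Lemma~\ref{lem:trees} to $H[U]$ and the restriction of $b$ to $U$ supplies the remaining values.

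There are fewer than $|V|$ steps. Each application of Lemma~\ref{lem:trees} multiplies the common denominator by an integer of polynomial bit length that does not depend on $b$. Hence the total running time is polynomial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:parity}]
Replacing $t(e)$ by $\min\{t(e),2\}$ preserves the hypothesis, so assume $t\le2$. Let $K=\lceil8/\eps\rceil$ and $\eta=\eps/4$. Replace each edge $e$ by $2\lceil Kt(e)/2\rceil$ parallel copies with the same reference orientation. The resulting graph is Eulerian, and its $T$-cuts have at least $2K$ edges.

Apply Lemma~\ref{lem:euler}, and let $\xi(e)$ be the sum of the values on the copies of $e$. Then $\partial\xi\equiv\one_T$ and
\[
|\xi(e)|\le(1+\eta)\Big(t(e)+\frac2K\Big)\le t(e)+2\eta+\frac4K\le t(e)+\eps.
\]
Finally, add an even integer to each $\xi(e)$ to bring it into $[-1,1]$. This preserves the congruence and does not increase $|\xi(e)|$.
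\end{proof}

\section{Approximation algorithms for $\APP$ and $\MPP$}\label{sec:postman}

We derive tolerances from the LP in Section~\ref{sec:tol}, bound the load on a single edge in Section~\ref{sec:edge}, and assemble the algorithm in Section~\ref{sec:alg}.

\subsection{The LP relaxation and its tolerances}\label{sec:tol}

A postman tour crosses every cut an even number of times, so it is feasible for \eqref{eq:LP}. The odd-cut inequalities can be separated by a minimum $T$-cut computation \cite{PR} with the nonnegative weights $x(e^+)+x(e^-)-1$. Thus \eqref{eq:LP} can be solved in polynomial time.

The next lemma is where parity and balance are combined.

\begin{lemma}\label{lem:tol}
Let $f\ge0$ be a circulation, and let $u\in\R_{\ge0}^E$ have sum at least $1$ on every odd cut. Define
\[
g(e)=\min\{f(e),1\},\qquad t(e)=\frac{g(e)}3+\Big(2-\frac{2g(e)}3\Big)u(e).
\]
Then $t$ has sum at least $2$ on every odd cut.
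\end{lemma}
\begin{proof}
Let $\delta(U)$ be an odd cut. Let $e_0\in\delta(U)$ maximize $g$, and put $\gamma=g(e_0)\le1$. The edges that cross the cut in the direction opposite to $e_0^+$ carry total flow at least $f(e_0)\ge\gamma$. So their $g$-values sum to at least $\gamma$, and $g(\delta(U))\ge2\gamma$. Therefore
\[
t(\delta(U))\ge\frac{2\gamma}3+\Big(2-\frac{2\gamma}3\Big)u(\delta(U))\ge2.\qedhere
\]
\end{proof}

\subsection{The expected load on one edge}\label{sec:edge}

In the following lemma, $f$ stands for the net LP flow on an edge and $1+y$ for its total LP usage. The number $d$ is the distance of its modular value from $1$. The quantity $\Phi$ will be its expected number of backward traversals.

\begin{lemma}\label{lem:edge}
Let $f,y\ge0$ satisfy $f\le1+y$. Put $g=\min\{f,1\}$ and $m=\frac43f$, and let
\[
0\le d\le\min\Big\{1,\ \frac g3+\Big(2-\frac{2g}3\Big)y\Big\}.
\]
Define $\omega(a)=\frac12\big(1-\frac12|a-m|\big)_+$. Then
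\[
\Phi:=\sum_{\sigma\in\{\pm1\}}\ \sum_{a\in1+\sigma d+2\Z}\omega(a)\,h\Big(\frac47a+\frac23f\Big)\le\frac57(1+y-f).
\]
\end{lemma}
\begin{proof}
Terms with $a\ge2$ vanish because the argument of $h$ exceeds $1$. Terms with $a\le-2$ vanish because $\omega(a)=0$. It remains to bound the four terms $a=\pm1\pm d$.

The terms $a=-1+d$ and $a=-1-d$ have total weight
\[
N(d)=\tfrac14(1+d-m)_++\tfrac14(1-d-m)_+.
\]
The value of $h$ is at most $1$ in the first of them, and at most $1+\frac47(d-\frac34)_+$ in the second. The second has weight at most $\frac1{16}$ if $d>\frac34$, and weight zero if $f\ge1$.

Put $r=\frac37-\frac m2$. In the terms $a=1-d$ and $a=1+d$, the values of $h$ are $(r+\frac47d)_+$ and $(r-\frac47d)_+$, respectively. Hence
\begin{equation}\label{eq:Phi}
\Phi\le N(d)+\omega(1-d)\big(r+\tfrac47d\big)_++\omega(1+d)\big(r-\tfrac47d\big)_++\tfrac1{28}\big(d-\tfrac34\big)_+,
\end{equation}
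and the last term can be omitted if $f\ge1$. Note that $\omega\le\frac12$. We consider three cases.

\medskip\noindent\emph{Case 1: $f\ge1$.}
Here $r<0$ and $N(d)=\frac14(1+d-m)_+$. Also,
\[
r+\tfrac47d=\tfrac12(1+d-m)-\tfrac1{14}(1-d)\le\tfrac12(1+d-m).
\]
So \eqref{eq:Phi} gives $\Phi\le\frac12(1+d-m)_+$. Since $d\le\frac13+\frac43y$, we have $1+d-m\le\frac43(1+y-f)$. Thus $\Phi\le\frac23(1+y-f)\le\frac57(1+y-f)$.

\medskip\noindent\emph{Case 2: $f<1$ and $\frac47d\le r$.}
The assumption implies $d\le\frac34$ and $d+m\le\frac67$. Hence $N(d)=\frac12(1-m)$ and $\omega(1\mp d)=\frac14(1+m\pm d)$. Substituting in \eqref{eq:Phi},
\[
\Phi\le\frac{1-m}2+\frac{(1+m)r}2+\frac27d^2=\frac57(1-f)-\frac49f^2+\frac27d^2.
\]
We have $0\le d+\frac f3\le1$ and $d-\frac f3\le2y$. Therefore
\[
\frac27d^2-\frac49f^2\le\frac27\Big(d+\frac f3\Big)\Big(d-\frac f3\Big)\le\frac47y,
\]
and the bound follows.

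\medskip\noindent\emph{Case 3: $f<1$ and $\frac47d>r$.}
The third term of \eqref{eq:Phi} vanishes, so $\Phi\le B(d)$, where
\[
B(s)=N(s)+\tfrac12\big(r+\tfrac47s\big)_++\tfrac1{28}\big(s-\tfrac34\big)_+.
\]
The function $N$ is even and convex. Hence $B$ is convex and nondecreasing on $[0,1]$. We evaluate it at two points:
\begin{align*}
B(f/3)&=\tfrac14(1-f)+\tfrac14\big(1-\tfrac53f\big)_++\tfrac12\big(\tfrac37-\tfrac{10}{21}f\big)_+
\le\big(\tfrac14+\tfrac14+\tfrac3{14}\big)(1-f)=\tfrac57(1-f),\\
B(1)&=1-\tfrac23f+\tfrac1{112}=\tfrac57\big(\tfrac32-f\big)-\big(\tfrac1{16}-\tfrac f{21}\big)\le\tfrac57\big(\tfrac32-f\big).
\end{align*}
Let $\tau=\min\{1,2y\}$. The hypothesis on $d$ gives $d\le(1-\tau)\frac f3+\tau$. Consequently,
\[
\Phi\le(1-\tau)B(f/3)+\tau B(1)\le\tfrac57\big(1-f+\tfrac\tau2\big)\le\tfrac57(1+y-f).\qedhere
\]
\end{proof}

\subsection{The rounding algorithm}\label{sec:alg}

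\begin{proof}[Proof of Theorem~\ref{thm:round}]
Name the two arcs of each edge so that $x(e^+)\ge x(e^-)$. Let $\bar x=(1+\eps)x$, and define
\[
f(e)=\bar x(e^+)-\bar x(e^-),\qquad y(e)=\bar x(e^+)+\bar x(e^-)-1,\qquad u(e)=x(e^+)+x(e^-)-1.
\]
Then $f$ is a circulation, $0\le f\le1+y$, and $y\ge u+\eps$. Let $T$ be the set of odd-degree vertices. The algorithm has four steps.
\begin{enumerate}
\item Define $g$ and $t$ from $f$ and $u$ as in Lemma~\ref{lem:tol}. By that lemma, Theorem~\ref{thm:parity} applies to $t$ and $T$. Let $\xi$ be the vector that it returns.
\item Choose $\sigma\in\{\pm1\}$ uniformly, and set $\psi=\one_E+\sigma\xi$. Then $\partial\psi\equiv\one_T+\sigma\one_T\equiv0$.
\item Use Lemma~\ref{lem:lift} to obtain a random circulation $p\equiv\psi$ with mean $\frac43f$.
\item Apply Lemma~\ref{lem:tour} to the circulation $\phi=\frac47p+\frac23f$, and return the tour $X$.
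\end{enumerate}
Each of the three random choices has polynomially many outcomes. So the distribution of $X$ can be computed in polynomial time.

Fix an edge $e$ and let $d=|\xi(e)|$. Then $d\le1$. Since $2-\frac23g(e)\ge1$ and $y(e)\ge u(e)+\eps$, we also have
\[
d\le t(e)+\eps\le\frac{g(e)}3+\Big(2-\frac{2g(e)}3\Big)y(e).
\]
By Lemmas~\ref{lem:tour} and~\ref{lem:lift}, $\E[X(e^-)]=\E[h(\phi(e))]$ is exactly the quantity $\Phi$ of Lemma~\ref{lem:edge} for $f(e)$, $y(e)$, and $d$. Hence
\[
\E[X(e^-)]\le\tfrac57\big(1+y(e)-f(e)\big)=\tfrac{10}7\,\bar x(e^-).
\]
Moreover, $\E[\phi]=(\frac47\cdot\frac43+\frac23)f=\frac{10}7f$. Thus
\[
\E[X(e^+)]=\E[X(e^-)]+\tfrac{10}7f(e)\le\tfrac{10}7\,\bar x(e^+).
\]
The bound on the integrality gap follows by letting $\eps$ tend to zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $\APP$, let $x$ be an optimal solution of \eqref{eq:LP}. For $\MPP$, first add the constraints $x(e^-)=0$ for all $e\in A$. Apply Theorem~\ref{thm:round} with $7\eps/10$ in place of $\eps$, and return the cheapest tour that has positive probability. Its cost is at most $(10/7+\eps)\,c^\top x$. An arc $a$ with $x(a)=0$ has $\E[X(a)]=0$, so the returned tour does not use it. In particular, the tour respects all one-way edges.
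\end{proof}

\section{Minimum cost nowhere-zero flows}\label{sec:nzf}

When all odd cuts are large, every edge can be given the same small tolerance. The lifted circulation then stays away from zero.

\begin{proof}[Proof of Theorem~\ref{thm:nzf}]
Let $x$ be an optimal solution of \eqref{eq:LP}, with the extra constraints $x(e^+)+x(e^-)\le k-1$ if $k$ is finite. This is a relaxation of $\WNZF(k)$. Name the arcs so that $f(e):=x(e^+)-x(e^-)\ge0$. Note that $x(e^-)\ge\frac12(1-f(e))_+$.

Let $d=(\rho-1)/(\rho+1)$, so that $\rho=(1+d)/(1-d)$. The function $s\mapsto(s-1)/(s+1)$ maps $\frac{\lambda+2}{\lambda-2}$ to $2/\lambda$ and has derivative at least $2/49$ on $[1,6]$. Hence $2/\lambda+\eps/25\le d<1$.

Apply Theorem~\ref{thm:parity} with error $\eps/25$, with $t(e)=2/\lambda$ for all $e$, and with $T$ the set of odd-degree vertices. We obtain $\xi$ with $|\xi(e)|\le d$ for all $e$ and $\partial(\one_E+\xi)\equiv0$. Lemma~\ref{lem:lift} gives a random circulation $p\equiv\one_E+\xi$ with mean $(1+d)f$. Every value of $p$ has absolute value at least $1-d$. So $\phi=p/(1-d)$ satisfies $|\phi(e)|\ge1$ for all $e$, and Lemma~\ref{lem:tour} turns it into a nowhere-zero flow $X$.

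The only negative value that $p(e)$ can take is $\xi(e)-1$. Its probability is
\[
\tfrac12\big(1+\xi(e)-(1+d)f(e)\big)_+\le\tfrac12\big(1+\xi(e)\big)\big(1-f(e)\big)_+.
\]
Since $h(s)=(-s)_+$ whenever $|s|\ge1$, we obtain
\[
\E[X(e^-)]\le\frac{1-\xi(e)^2}{1-d}\cdot\frac{(1-f(e))_+}{2}\le\rho\,x(e^-).
\]
As $\E[\phi]=\rho f$, it follows that $\E[X(e^+)]\le\rho\,x(e^+)$ too. The cheapest outcome therefore costs at most $\rho\,c^\top x$.

For finite $k$, we have
\[
|\phi(e)|\le\frac{(1+d)(k-1)+2}{1-d}=\rho k+1.
\]
So all flow values are at most $\lceil\rho k\rceil+1$, as required. For $\APP$ and $\MPP$, apply the same rounding to the LP solutions used in the proof of Theorem~\ref{thm:main}.
\end{proof}

\section{Conclusion}

We have shown that $3/2$ is not the approximation threshold for the mixed or the asymmetric postman problem. We have not determined that threshold, and we do not know whether $10/7$ is the integrality gap of \eqref{eq:LP}.

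Three questions remain. First, can the factor be lowered to $4/3$? Our analysis is tight on a cut of three edges in which two opposite one-way edges have LP value $3/2$ and the third edge has value $1/2$ in each direction. A separate treatment of such cuts is a natural next step. Second, the exponent of our running time depends on $\eps$ through Lemma~\ref{lem:cond}. Can Theorem~\ref{thm:parity} be implemented in time polynomial in the input size and $1/\eps$? Third, can tolerances that depend on the LP solution improve the guarantee of Theorem~\ref{thm:nzf} in graphs with small odd cuts?

\begin{thebibliography}{99}

\bibitem{AGMOS} A.~Asadpour, M.~X. Goemans, A.~M\k{a}dry, S.~Oveis Gharan, and A.~Saberi. An $O(\log n/\log\log n)$-approximation algorithm for the asymmetric traveling salesman problem. \emph{Operations Research}, 65:1043--1061, 2017.

\bibitem{CLR} K.~Chandrasekaran, S.~Liu, and R.~Ravi. Minimum cost nowhere-zero flows and cut-balanced orientations. arXiv:2504.18767, 2025.

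\bibitem{CS} C.~Chekuri and F.~B. Shepherd. Approximate integer decompositions for undirected network design problems. \emph{SIAM Journal on Discrete Mathematics}, 23:163--177, 2009.

\bibitem{EJ} J.~Edmonds and E.~L. Johnson. Matching, Euler tours and the Chinese postman. \emph{Mathematical Programming}, 5:88--124, 1973.

\bibitem{Fre} G.~N. Frederickson. Approximation algorithms for some postman problems. \emph{Journal of the ACM}, 26:538--554, 1979.

\bibitem{GW} M.~Gr\"otschel and Z.~Win. A cutting plane algorithm for the windy postman problem. \emph{Mathematical Programming}, 55:339--358, 1992.

\bibitem{Jaf1} A.~Jafari. Graphic additive bases and graph flows. Preprint, 2026.

\bibitem{Jaf2} A.~Jafari. The modular Nash--Williams theorem. arXiv:2610.07034, 2026.

\bibitem{Lov} L.~Lov\'asz. On some connectivity properties of Eulerian graphs. \emph{Acta Mathematica Academiae Scientiarum Hungaricae}, 28:129--138, 1976.

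\bibitem{LTWZ} L.~M. Lov\'asz, C.~Thomassen, Y.~Wu, and C.-Q. Zhang. Nowhere-zero $3$-flows and modulo $k$-orientations. \emph{Journal of Combinatorial Theory, Series B}, 103:587--598, 2013.

\bibitem{LP} R.~Lyons and Y.~Peres. \emph{Probability on Trees and Networks}. Cambridge University Press, 2016.

\bibitem{Min} E.~Minieka. The Chinese postman problem for mixed networks. \emph{Management Science}, 25:643--648, 1979.

\bibitem{PR} M.~W. Padberg and M.~R. Rao. Odd minimum cut-sets and $b$-matchings. \emph{Mathematics of Operations Research}, 7:67--80, 1982.

\bibitem{Pap} C.~H. Papadimitriou. On the complexity of edge traversing. \emph{Journal of the ACM}, 23:544--554, 1976.

\bibitem{RV1} B.~Raghavachari and J.~Veerasamy. A $3/2$-approximation algorithm for the mixed postman problem. \emph{SIAM Journal on Discrete Mathematics}, 12:425--433, 1999.

\bibitem{RV2} B.~Raghavachari and J.~Veerasamy. Approximation algorithms for the asymmetric postman problem. In \emph{Proceedings of SODA}, pages 734--741, 1999.

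\bibitem{Sch} A.~Schrijver. \emph{Combinatorial Optimization: Polyhedra and Efficiency}. Springer, 2003.

\bibitem{Sey} P.~D. Seymour. Nowhere-zero $6$-flows. \emph{Journal of Combinatorial Theory, Series B}, 30:130--135, 1981.

\bibitem{Tho} C.~Thomassen. The weak $3$-flow conjecture and the weak circular flow conjecture. \emph{Journal of Combinatorial Theory, Series B}, 102:521--529, 2012.

\bibitem{Tut} W.~T. Tutte. A contribution to the theory of chromatic polynomials. \emph{Canadian Journal of Mathematics}, 6:80--91, 1954.

\bibitem{Win} Z.~Win. On the windy postman problem on Eulerian graphs. \emph{Mathematical Programming}, 44:97--112, 1989.

\end{thebibliography}

\end{document}
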